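\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\frakn}{\mathfrak n}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frakq}{\mathfrak q}
\newcommand{\frakz}{\mathfrak z}

\begin{document}
\title{The Kerr metric has a perfect fluid source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct stationary axisymmetric solutions of the free boundary Einstein--Euler equations on $\bbR^4$ in which the fluid fills a ball and the entire vacuum region is isometric to part of a Kerr spacetime. The mass and the angular momentum are arbitrary. The density and the pressure are positive in the body, the fluid variables are Lipschitz, and there is no surface layer. The body has a core with meridional circulation and a differentially rotating envelope. The envelope is obtained by treating the Einstein equations as a control system in the radial direction. We also prove that, to second order in the angular velocity, a rigidly rotating star with nonincreasing density always has a larger quadrupole moment than Kerr.
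\end{abstract}
\maketitle

\section{Introduction}
An isolated body of ideal fluid with world tube $\Omega$ is described by the Einstein--Euler equations
\begin{equation}\label{eq:EE}
G_{\mu\nu}=\begin{cases}(\rho+p)u_\mu u_\nu+pg_{\mu\nu}&\text{in }\Omega,\\ 0&\text{in }\Omega^c,\end{cases}
\qquad \nabla_\mu(\frakn u^\mu)=0\quad\text{in }\Omega .
\end{equation}
Here $u$ is the unit velocity, $\rho$ the energy density, $p$ the pressure and $\frakn$ the particle density. On the free boundary $\partial\Omega$ the pressure vanishes and $u$ is tangential. The first and second fundamental forms induced on $\partial\Omega$ from its two sides must agree. We use the equation of state
\begin{equation}\label{eq:eos}
\rho=\tfrac12(\frakn^2+s),\qquad p=\tfrac12(\frakn^2-s),
\end{equation}
where $s>0$ is an entropy variable. For constant $s$ this is the hard phase of \cite{Ch}, in which sound travels at the speed of light. Miao and Shahshahani \cite{MS} proved local well-posedness of the free boundary problem for irrotational hard phase bodies, as a basis for studying the motion and the fields of gravitating bodies. This paper concerns one of the oldest questions about these fields: can the metric outside a fluid body be the Kerr metric?

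We allow a more general exterior. Consider a vacuum metric in Weyl coordinates,
\[
g_{\rm ext}=-e^{2U}dt^2+e^{-2U}\big(e^{2\gamma}(dW^2+dz^2)+W^2(d\varphi-\bar\omega\,dt)^2\big),
\qquad (W,z)=(r\sin\theta,r\cos\theta),
\]
defined for large $r$. We call it \emph{admissible} if $U$, $\bar\omega$ and $\gamma/\sin^2\theta$ are real analytic functions of $(1/r,\sin^2\theta)$ near $\{0\}\times[0,1]$, and
\begin{equation}\label{eq:adm}
U=-\frac Mr+O(r^{-3}),\qquad \bar\omega=\frac{2J}{r^3}+O(r^{-4}),\qquad \gamma=O(r^{-2}),\qquad M>0,\quad J\neq0 .
\end{equation}
Every Kerr metric with $M>0$ and $J\ne0$ is admissible. This is read off from its Boyer--Lindquist form by substituting $W^2=(r_B^2-2Mr_B+J^2/M^2)\sin^2\theta_B$ and $z=(r_B-M)\cos\theta_B$.

\begin{theorem}\label{thm:main}
Let $g_{\rm ext}$ be a Kerr metric with $M>0$ and $J\ne0$, or any other admissible metric, and let $K\geq2$. For every sufficiently small $\lambda>0$ there is a stationary axisymmetric solution of the free boundary problem \eqref{eq:EE}--\eqref{eq:eos} on $\bbR^4$ with the following properties.
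\begin{enumerate}
\item $\Omega$ is the product of $\bbR$ with a ball, whose radius is comparable to $M/\lambda$. The whole of $\Omega^c$ is isometric to the exterior of a timelike tube in $g_{\rm ext}$.
\item The functions $\rho,p,\frakn,s,u$ are Lipschitz on $\overline\Omega$ and the metric is $C^2$ in $\Omega$. We have $0<p\le C\lambda\rho$ in $\Omega$, and the Taylor sign condition $dp\neq0$ holds on $\partial\Omega$. The entropy is a positive constant up to a factor $1+O(\lambda)$.
\item A timelike tube divides $\Omega$ into a core, where the solution is analytic, and an envelope, where it is $C^K$ and the flow is circular.
\end{enumerate}
\end{theorem}

There is no restriction on $J/M^2$. The body is large compared with $M$, it does not rotate rigidly, and we make no claim about its stability. Our second result shows that slow rigid rotation cannot produce the Kerr field, however compact the star. We normalize the quadrupole moment $Q$ so that it equals $J^2/M$ for Kerr.

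\begin{theorem}\label{thm:rigid}
Consider a regular static spherical star of finite radius, with $p\geq0$ and with positive, radially nonincreasing density. In Hartle's expansion \cite{Ha} for rigid rotation, the leading (second order) coefficient of $Q-J^2/M$ is strictly positive.
\end{theorem}

Theorem~\ref{thm:rigid} is a statement about the second order equations. Whether an exact solution in rapid rigid rotation can have a Kerr exterior is not decided here.

The search for a material source began soon after Kerr's discovery \cite{Kerr}; see \cite{Boyer,Her,Kra}. Interiors with anisotropic stresses are known, for example \cite{HPH}. For perfect fluids, Roos \cite{Roos} studied the local problem near the surface. As far as we know, no perfect fluid interior that is regular throughout the body has been shown to exist, and the available evidence was negative. Rigidly rotating polytropes are excluded in the post-Minkowskian approximation \cite{MMR}. The computations of \cite{BW,BF,FK} led to the conjecture that $Q>J^2/M$ for all rigidly rotating fluid bodies, and Theorem~\ref{thm:rigid} confirms it in the slow rotation limit. Rotating relativistic stars close to Newtonian ones were constructed by Heilig \cite{Hei} and Makino \cite{Mak}, and Hartle's scheme was put on a rigorous footing in \cite{MRV}. In those works the exterior field is an outcome of the construction. Here it is prescribed, which imposes two infinite sequences of conditions, on the mass multipoles and on the current multipoles.

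Several ideas in the proof come from elsewhere. The flow in the core is a stratified relative of Hill's spherical vortex \cite{Hill} and of Prendergast's magnetic equilibrium \cite{Pre}. Relativistic stars with meridional circulation were computed numerically in \cite{BSM}. In the envelope we apply controls on a sequence of shrinking intervals, as in \cite{LR}, and we work near a specially chosen trajectory along which the system is controllable, as in Coron's return method \cite{Cor}.

\subsection{The equations for a circular flow and the plan of the proof}\label{subsec:eqs}
Let $q$ be a Riemannian metric on a surface and let $U,W,\bar\omega$ be functions on it. Consider
\begin{equation}\label{eq:circ}
g=-f\,dt^2+f^{-1}\big(q+W^2(d\varphi-\bar\omega\,dt)^2\big),\qquad f=e^{2U}.
\end{equation}
We recall the standard curvature formulas (see \cite{BW,Gou}). Derivatives refer to $q$, and $^\circ$ denotes the trace-free part. The Einstein tensor is block diagonal. Its block orthogonal to the Killing orbits equals that of $pg$ if and only if
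\begin{equation}\label{eq:hess0}
\nabla^2W=W\Big(\frac pf\,q-2(dU^2)^\circ+\frac{W^2}{2f^2}(d\bar\omega^2)^\circ\Big).
\end{equation}
Let $e_0,e_3$ be the unit vectors along $\partial_t+\bar\omega\partial_\varphi$ and $\partial_\varphi$. If \eqref{eq:hess0} holds, write the contravariant form of $G-pg$ as $a_0\,e_0\otimes e_0+a_1(e_0\otimes e_3+e_3\otimes e_0)+a_2\,e_3\otimes e_3$. Then
\begin{equation}\label{eq:a}
\div\Big(\frac{W^3}{f^{2}}\nabla\bar\omega\Big)=-\frac{2W^2}{f^{2}}a_1,\qquad
dp=-(a_0+a_2)\,dU+a_2\frac{dW}W-a_1\frac Wf\,d\bar\omega ,
\end{equation}
the second equation being the Bianchi identity. A perfect fluid with $u$ parallel to $e_0+ve_3$ corresponds to $a_1=a_0v$, $a_2=a_0v^2$ and $\rho+p=a_0(1-v^2)$.

We introduce two small parameters, $\lambda$ for the strength of the field and $\kappa$ for the ratio of centrifugal force to gravity, and we set
\begin{equation}\label{eq:scale}
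U=\lambda\nu,\quad \bar\omega=\lambda\sqrt{\lambda\kappa}\,\omega,\quad p=\lambda^2fP,\quad a_0=\lambda e,\quad v=\sqrt{\lambda\kappa}\,Ww .
\end{equation}
Our coordinates are $\nu$ and $y=W^2$. Let $n=\nabla\nu/|\nabla\nu|$ and define $m,k,\sigma,Z,c$ by
\[
m=|\nabla\nu|,\quad nW=kW,\quad \sigma=n\omega,\quad |\nabla W|^2=1+\lambda^2yZ,\quad c=1+\lambda^2yZ-yk^2 .
\]
Then
\begin{equation}\label{eq:frame}
n=m\,\partial_\nu+2yk\,\partial_y,\qquad l=2\sqrt{yc}\,\partial_y
\end{equation}
is an orthonormal frame. For round spheres in Euclidean space, $k=1/r$ and $c=\cos^2\theta$. With
\[
\Lambda=\frac{\lambda\kappa y}{4f^2},\qquad N=m^2-\Lambda(\sigma^2-4yc\,\omega_y^2),
\]
equation \eqref{eq:hess0} says that $(\lambda^2W)^{-1}\nabla^2W$ has the components $P-N$, $P+N$ and $4\sqrt{yc}\,\Lambda\sigma\omega_y$ on $(n,n)$, $(l,l)$ and $(n,l)$. We have $\nabla_nn=m^{-1}(lm)\,l$ and $\nabla_ln=hl$, where the $(n,l)$ component gives $h=k+2yk_y-4\lambda^2y\Lambda\sigma\omega_y$. The two components of $d|\nabla W|^2=2\nabla^2W(\nabla W,\cdot)$, together with the $(n,n)$ component, give
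\begin{align}
(yZ)_y&=P+N+4yk\Lambda\sigma\omega_y,\label{eq:m}\\
mZ_\nu&=-4kN+8(c-yk^2)\Lambda\sigma\omega_y,\label{eq:Z}\\
mk_\nu&=2c\,m_y/m-k^2-2ykk_y+\lambda^2(P-N).\label{eq:k}
\end{align}
For a perfect fluid, the definition of $\sigma$ and the equations \eqref{eq:a} become
\begin{align}
m\omega_\nu&=\sigma-2yk\omega_y,\label{eq:om}\\
m\sigma_\nu&=-2ew-2yk\sigma_y-(h+3k-4\lambda m)\sigma-4yc\,\omega_{yy}-(8c+2yc_y-4yc\,m_y/m)\omega_y,\label{eq:sig}\\
(fP)_\nu&=-e\big(1+\lambda\kappa yw^2+\lambda\kappa yf^{-1}w\omega_\nu\big),\qquad
fP_y=\kappa e\big(\tfrac12w^2-\lambda yf^{-1}w\omega_y\big).\label{eq:ew}
\end{align}
We regard $P(\nu,y)$ as a control. Equation \eqref{eq:m} determines $m$, and \eqref{eq:ew} determines $e$ and $w$. What remains is an evolution in $\nu$ for $(Z,k,\omega,\sigma)$. It is regular on the axis $y=0$, at the equator $c=0$, and at $\lambda=0$.

\begin{lemma}\label{lem:converse}
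Let $\lambda,\kappa>0$, and consider a smooth real solution of \eqref{eq:m}--\eqref{eq:ew} on $I\times[0,y_1]$ with $m>0$, $e>0$ and $\lambda\kappa yw^2<1$. Suppose that $c_y<0$ and that $c(\nu,\cdot)$ has a zero $y_e(\nu)<y_1$. Then \eqref{eq:circ}, \eqref{eq:scale} and \eqref{eq:frame}, with $y=y_e(\nu)\sin^2\theta$, define a smooth solution of \eqref{eq:EE}--\eqref{eq:eos} filled with fluid on $\bbR\times I\times S^2$.
\end{lemma}
\begin{proof}
Equations \eqref{eq:m}--\eqref{eq:k} give $nc=c\,(8\lambda^2y\Lambda\sigma\omega_y-4ykm_y/m)$. So $n$ is tangent to both $\{y=0\}$ and $\{y=y_e\}$, and $n(\sin^2\theta)$ is divisible by $\sin^2\theta\cos^2\theta$. Hence
\[
q+W^2d\varphi^2=m^{-2}d\nu^2+y_e\Big(\frac{\cos^2\theta}{c}(d\theta+\beta\sin\theta\cos\theta\,d\nu)^2+\sin^2\theta\,d\varphi^2\Big),
\]
where $\beta$ and $c^{-1}\cos^2\theta>0$ are smooth functions of $(\nu,\sin^2\theta)$. The second of these equals $1$ at the poles, so the metric is smooth on $I\times S^2$.

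By \eqref{eq:m}--\eqref{eq:k}, the two sides of \eqref{eq:hess0} agree on $(\nabla W,\cdot)$ and on $(n,n)$. Off the equator $\nabla W$ and $n$ are independent, so \eqref{eq:hess0} holds, and with it \eqref{eq:a}. The equations \eqref{eq:a} determine $a_0,a_1,a_2$ wherever $W\,dU\wedge dW\neq0$. Comparing with \eqref{eq:om}--\eqref{eq:ew} we find $(a_0,a_1,a_2)=\lambda e\,(1,v,v^2)$. Finally put $\frakn^2=\rho+p$ and $s=\rho-p$. The current $\frakn u$ is divergence free, because it is invariant and tangent to the Killing orbits.
\end{proof}

The proof of Theorem~\ref{thm:main} has three parts. Rotation makes a weakly gravitating star far more oblate than the Kerr field allows. In Section~\ref{sec:core} we therefore construct a core whose circulation makes it prolate, surrounded by a static layer. In Section~\ref{sec:control} we show that an open set of analytic Cauchy data for \eqref{eq:m}--\eqref{eq:ew} can be steered exactly onto this static layer. The difficulty is that one control has to act on two elliptic fields. It is overcome by letting $w$ vanish like a power of the distance to the static layer. The mass multipoles respond to $w^2$ and the current multipoles to $w$, and these two responses then stay independent on every dyadic scale. In Section~\ref{sec:match} an explicit first order computation places the Kerr data in the open set. Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid}, which is independent of the rest.

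\section{The core}\label{sec:core}
We write $\frakz=z+i\varpi=re^{i\theta}$ and $\partial=\partial_\frakz$. In this section $\nabla,\div,\Delta$ are the flat operators of the plane, and $\Delta_n=\Delta+(n-2)\varpi^{-1}\partial_\varpi$ is the axisymmetric Laplacian of $\bbR^n$. We let $Y_2=\frac12(3\cos^2\theta-1)$. The metric is
\begin{equation}\label{eq:coremetric}
g=-f(dt+\calA)^2+f^{-1}\big(e^{2\zeta}(d\varpi^2+dz^2)+W^2d\varphi^2\big),\qquad f=e^{2U},\quad U=\lambda\nu,\quad W=\varpi B,
\end{equation}
where $\calA$ is a one-form in $(\varpi,z)$, and $\nu,B,\zeta$ are even in $\varpi$ and in $z$. Define
\begin{equation}\label{eq:Pstar}
P_*(\nu)=\frac{6(e^{4\lambda d}-f)}{\lambda f^2}=12(2d-\nu)+O(\lambda),\qquad \chi_0=\frac{(1-r^2)^2}{28}.
\end{equation}

\begin{proposition}\label{prop:core}
There is $r_1>1$ such that, for all small parameters $\lambda>0$, $\kappa_1>0$, $\kappa_2$ and $d$, there is a fluid solution of \eqref{eq:EE}--\eqref{eq:eos} of the form \eqref{eq:coremetric} on $\{r<r_1\}$ with the following properties. Here $\epsilon=\lambda+\kappa_1+|\kappa_2|$.
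\begin{enumerate}
\item The solution is analytic on each side of $r=1$. The metric is $C^2$ and the fluid variables are Lipschitz. Moreover $\nu=r^2-1+O(\epsilon)$, $\lambda^{-2}p=12(2d+1-r^2)+O(\epsilon)$ and $s=12\lambda(1+O(\kappa_1))$.
\item For $r\geq1$, after a change of $t$, it is a solution $(Z_*,k_*)$ of \eqref{eq:m}--\eqref{eq:ew} with $P=P_*(\nu)$ and $\omega=\sigma=w=0$. The functions $Z_*,k_*$ are holomorphic in the parameters and in $(\nu,y)$ on a fixed neighborhood of $\{0\}\times[0,1]$. At $\epsilon=0$ we have $m_*=2r$ and $k_*=1/r$, with $r^2=1+\nu$.
\item After the change of coordinates $\frakz\mapsto\frakz+\kappa_2\frakz^3$ we have $B=1+O(\lambda^2)$ and $\zeta=O(\lambda^2)$. In the static layer
\[
\nu=r^2-1+\dot\nu_0(r)+(c_+r^2+c_-r^{-3})Y_2+O(\epsilon^2),
\]
where $\dot\nu_0$ is linear in $(\lambda,\kappa_1,\kappa_2)$ and
\[
c_-=-\frac{\kappa_1}{15}\int_0^1r^6\chi_0\,dr,\qquad c_+=C_1\kappa_1+C_2\kappa_2,\qquad C_2\neq0 .
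\]
\end{enumerate}
\end{proposition}

\subsection{The equations for a meridional flow}
With $V=\frakn u$, the Einstein equations for \eqref{eq:eos} read $R_{\mu\nu}=V_\mu V_\nu+\frac s2g_{\mu\nu}$. We take
\[
V^\flat=-E(\psi)(dt+\calA)+\mathfrak v,\qquad \mathfrak v=W^{-1}{*d\psi},\qquad s=s(\psi),
\]
with $*$ the planar Hodge star. Then $V$ is divergence free. Let $\hat g$ be the three-metric in parentheses in \eqref{eq:coremetric}, and let $\Theta=f^2\,\hat*\,d\calA$ be the twist form. The standard reduction along $\partial_t$ (see \cite[Chapter 18]{Ste}) turns the Einstein equations into
\begin{gather*}
\hat\delta(f^2d\calA)=2E\mathfrak v,\qquad \hat\Delta U=\frac{E^2}{f^2}-\frac s{2f}-\frac{|\Theta|^2}{2f^2},\\
\Ric(\hat g)=2dU^2+\frac{\Theta^2}{2f^2}+\mathfrak v^2+\Big(\frac sf-\frac{E^2}{f^2}\Big)\hat g .
\end{gather*}
The first equation is solved by
\begin{equation}\label{eq:dA}
d\calA=-\frac{2e^{2\zeta}\,\Xi}{Wf^2}\,{*1},\qquad \Xi=\int_0^\psi E,
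\end{equation}
and then $\Theta=\pm2\Xi\,d\varphi$. In terms of
\[
\Pi(W,U,\psi)=W\Big(\frac{E^2}{f^2}-\frac sf\Big)-\frac{2\Xi^2}{Wf^2}
\]
the other two are equivalent to
\begin{gather}
\Delta W=e^{2\zeta}\Pi,\qquad \div(W\nabla U)=-\tfrac14e^{2\zeta}\Pi_U,\label{eq:core1}\\
H_0:=\Delta\zeta+|\nabla U|^2+\frac{|\nabla\psi|^2}{2W^2}-\tfrac12e^{2\zeta}\Pi_W=0,\qquad
H:=\partial^2W-2\partial\zeta\,\partial W+2W(\partial U)^2-\frac{(\partial\psi)^2}W=0.\label{eq:core2}
\end{gather}
We adjoin the Euler equation, which takes the form
\begin{equation}\label{eq:core3}
\div(W^{-1}\nabla\psi)=\tfrac12e^{2\zeta}\Pi_\psi .
\end{equation}
For real functions $a,F$ one has $4\bar\partial(a(\partial F)^2)=2\partial F\,\div(a\nabla F)-|\nabla F|^2\partial a$. Hence \eqref{eq:core1} and \eqref{eq:core3} imply
\begin{equation}\label{eq:bianchi}
4\bar\partial H=-2H_0\,\partial W .
\end{equation}

We make the choices
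\[
\psi=\lambda\sqrt{\kappa_1}\,\varpi^2\chi,\qquad s=12\lambda-\sqrt{\kappa_1}\,\psi,\qquad E^2=12\lambda e^{4\lambda d}-\sqrt{\kappa_1}\,e^{-4\lambda/7}\psi,\qquad E>0 .
\]
Equations \eqref{eq:core1} and \eqref{eq:core3} become
\begin{equation}\label{eq:coresys}
\begin{split}
\Delta_4B&=\lambda^2F_1,\\
\Delta_3\nu&=e^{2\zeta}\big(6-\tfrac12\kappa_1\varpi^2\chi\big)-B^{-1}\nabla B\cdot\nabla\nu+\lambda F_2,\\
\Delta_5\chi-\nu&=B^2e^{2\zeta}\big(\nu+\tfrac27\big)-\nu+B^{-1}\big(\nabla B\cdot\nabla\chi+2\chi\,\varpi^{-1}B_\varpi\big)+\lambda F_3,
\end{split}
\end{equation}
where the $F_i$ are analytic functions of $(\varpi^2,B,\nu,\chi,\zeta)$ and of $(\lambda,\kappa_1,d)$. In place of \eqref{eq:core2} we impose only $\operatorname{Re}(\frakz H/\partial W)=0$, that is,
\begin{equation}\label{eq:zeta}
r\partial_r\zeta=\operatorname{Re}\Big[\frac{\frakz}{\partial W}\Big(\partial^2W+2\lambda^2W(\partial\nu)^2-\lambda^2\kappa_1\frac\varpi B(2\chi\partial\varpi+\varpi\partial\chi)^2\Big)\Big],\qquad \zeta(0)=\log B(0).
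\end{equation}
The boundary conditions are
\begin{equation}\label{eq:corebc}
B=1+\kappa_2(3z^2-\varpi^2),\qquad \chi=\partial_r\chi=0\qquad\text{on }r=1 .
\end{equation}
No condition is placed on $\nu$. At $\epsilon=0$ a solution is $(B,\zeta,\nu,\chi)=(1,0,r^2-1,\chi_0)$.

\subsection{Linear theory}
For $S\geq2$ and $b\geq0$ let $\calW^b$ be the space of power series in $\frakz,\bar\frakz$, written as $F=\sum_{|k|\le a}F_{ak}r^ae^{ik\theta}$, with norm
\[
\|F\|_b=\sum|F_{ak}|(1+a)^b\,2^aS^{|k|}.
\]
This is a Banach algebra, and $\partial,\bar\partial:\calW^{b+1}\to\calW^b$ are bounded. Let $\calW^b_e$ be the subspace of functions that are even in $\varpi$ and $z$. It is spanned by $r^a\cos k\theta$ with $a,k$ even.

\begin{lemma}\label{lem:linear}
If $S$ is large, the following hold.
\begin{enumerate}
\item The operator $\varpi^{-1}\partial_\varpi:\calW_e^{b+1}\to\calW^b_e$ is bounded.
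\item For $n=3,4,5$, $\Delta_n$ has a bounded right inverse $\calG_n:\calW_e^b\to\calW_e^{b+1}$ with zero boundary values on $r=1$.
\item There is a bounded map $\calW_e^0\times\calW_e^1\to\calW_e^1\times\calW_e^2$, $(F,\tilde F)\mapsto(\nu,\chi)$, such that $\Delta_3\nu=F$, $\Delta_5\chi-\nu=\tilde F$, and $\chi=\partial_r\chi=0$ on $r=1$.
\end{enumerate}
None of these operators increases the highest angular frequency.
\end{lemma}
\begin{proof}
For even $k$ we have
\[
\Delta_n(r^a\cos k\theta)=r^{a-2}\Big((a-k)(a+k+n-2)\cos k\theta-(n-2)k\big(2\cos(k-2)\theta+\dots+2\cos2\theta+1\big)\Big).
\]
Since $\varpi^{-1}\partial_\varpi=\Delta_3-\Delta_2$, this proves (1). Define
\[
\calG_n^0(r^a\cos k\theta)=\frac{(r^{a+2}-r^k)\cos k\theta}{(a+2-k)(a+k+n)}.
\]
The denominator is at least $2(a+k+3)$. So $\calG_n^0:\calW_e^b\to\calW_e^{b+1}$ is bounded uniformly in $S$, and $\|\Delta_n\calG_n^0-1\|\le3/(S^2-1)$ on $\calW_e^b$. Thus $\calG_n=\calG_n^0(\Delta_n\calG_n^0)^{-1}$ proves (2).

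Let $\calH^b\subset\calW_e^b$ be the closed span of the functions $r^k\cos k\theta$. We identify its elements with their restrictions to $r=1$. Let $\calN F=\partial_r\calG_5F|_{r=1}$. The corresponding operator for $\calG_5^0$ sends $r^a\cos k\theta$ to $(a+k+5)^{-1}\cos k\theta$. It is bounded from $\calW_e^1$ to $\calH^2$ and restricts to an isomorphism $\calH^1\to\calH^2$, with bounds independent of $S$. For $\eta\in\calH^1$ the function $\mathcal T\eta=\eta-\calG_3\Delta_3\eta$ is annihilated by $\Delta_3$, and $\|\mathcal T\eta-\eta\|_1\le CS^{-2}\|\eta\|_1$. Therefore $\calN\mathcal T:\calH^1\to\calH^2$ is invertible for large $S$. Now (3) holds with
\[
\nu=\calG_3F-\mathcal T(\calN\mathcal T)^{-1}\calN(\tilde F+\calG_3F),\qquad \chi=\calG_5(\tilde F+\nu).
\]
The last assertion follows from the formulas, because all the inverses are given by Neumann series.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:core}}
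{\bf Step 1: The ball.} Take $B,\chi\in\calW_e^2$ and $\nu,\zeta\in\calW_e^1$. The right sides of \eqref{eq:coresys} lie in $\calW_e^1$, $\calW_e^0$ and $\calW_e^1$, respectively. The right side of \eqref{eq:zeta} lies in $\calW_e^0$ and has no constant term, and $(r\partial_r)^{-1}$ maps such series into $\calW_e^1$. Note also that $\Delta_4(3z^2-\varpi^2)=0$. Lemma~\ref{lem:linear} thus reduces \eqref{eq:coresys}--\eqref{eq:corebc} to a fixed point problem for an analytic map. At the solution for $\epsilon=0$ the derivative of this map is nilpotent. Indeed, to first order the new $B$ is independent of the unknowns, the new $\zeta$ depends only on $B$, and the new $(\nu,\chi)$ depends only on $(B,\zeta)$. The implicit function theorem gives a solution that is holomorphic in the parameters, and real when they are real.

We check \eqref{eq:core2}. By \eqref{eq:zeta}, $H=i\varsigma\,\partial W/\frakz$ with $\varsigma$ real and $\varsigma(0)=0$. By \eqref{eq:bianchi}, $\bar\partial H/\partial W$ is real. The vanishing of its imaginary part reads
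\[
\frac{\partial_r\varsigma}{2r}+\varsigma\operatorname{Re}\frac{\partial\bar\partial W}{\frakz\,\partial W}=0 .
\]
So $|\partial_r\varsigma|\le C|\varsigma|$, whence $H=0$ and then $H_0=0$. On the axis $H=\frac i2(B\zeta_z-B_z)$. Therefore $\zeta=\log B$ there, which is the condition for $\hat g$ to be regular.

{\bf Step 2: The static layer.} For $r\geq1$ put $\psi=0$, and solve \eqref{eq:core1} and $H_0=0$ for $(B,\nu,\zeta)$ with the Cauchy data on $r=1$ furnished by Step 1. In the variables $(r,\sin^2\theta)$ these equations have analytic coefficients. The Cauchy--Kovalevskaya theorem gives a solution on a fixed complex neighborhood of $\{1\}\times[0,1]$, holomorphic in the parameters. Since $\psi$ and $\nabla\psi$ vanish on $r=1$, the second derivatives of $B,\nu,\zeta$ are continuous there, and $V$ and $s$ are Lipschitz. In particular $H=0$ on $r=1$. As $H$ is holomorphic by \eqref{eq:bianchi}, it vanishes identically, and the axis is regular as before.

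We solve \eqref{eq:dA} by radial integration, with $\calA=\calA_\theta\,d\theta$. This is a $C^2$ one-form on the three-dimensional ball. For $r\geq1$ it is the differential of a smooth function on $S^2$, and a change of $t$ removes it there. The pressure is given by $2p=E^2/f-f|\mathfrak v|_{\hat g}^2-s$, which yields (1) and \eqref{eq:Pstar}. The pair $(\nu,y)$ is a holomorphic coordinate system near $\{1\}\times[0,1]$. In it $m_*$, $k_*$ and $Z_*=y^{-1}\int_0^y(m_*^2+P_*)\,dy$ are holomorphic. This proves (2).

{\bf Step 3: The first variation.} The parameter $\lambda$ enters the equations for $B$ and $\zeta$ with a factor $\lambda^2$. For $\lambda=0$ their solution is $W=\operatorname{Im}(\frakz+\kappa_2\frakz^3)$, $e^\zeta=|1+3\kappa_2\frakz^2|$. This gives the first claim in (3). By Lemma~\ref{lem:linear}, the first variations of all unknowns at $\epsilon=0$ contain only the angular frequencies $0$ and $2$. The Cauchy problem and the change of coordinates preserve this property. In the new coordinates the core is $\{r<1+\kappa_2\cos2\theta\}$ to first order, and the variations $\dot\nu,\dot\chi$ satisfy
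\begin{gather*}
\Delta_3\dot\nu=-\tfrac12\kappa_1\varpi^2\chi_0\mathbf 1_{r<1}+\lambda\cdot(\text{radial}),\qquad \Delta_5\dot\chi=\dot\nu+\lambda\cdot(\text{radial})\quad(r<1),\\
\dot\chi=0,\quad \partial_r\dot\chi=-\kappa_2\chi_0''(1)\cos2\theta\qquad\text{on }r=1 .
\end{gather*}
Since $\varpi^2=\frac23r^2(1-Y_2)$, the $Y_2$ component of $\Delta_3\dot\nu$ is $\frac13\kappa_1r^2\chi_0\mathbf 1_{r<1}$. Green's identity with $r^2Y_2$ gives the formula for $c_-$. The variation with respect to $\lambda$ is radial, so $c_+=C_1\kappa_1+C_2\kappa_2$. Suppose $C_2=0$. For $\lambda=\kappa_1=0$ the function $\dot\nu$ would then be constant, and so $\dot\chi$ would be radial. This contradicts its Neumann data. \qed

\section{The envelope and the iteration}\label{sec:control}
Let $D_\varrho=\{y\in\mathbb C:\operatorname{dist}(y,[0,1])<\varrho\}$, and let $\|\cdot\|_\varrho$ now denote the supremum norm on $D_\varrho$. All functions of $y$ will be holomorphic, and real for real $y$. Fix $\varrho>0$ so small that $Z_*,k_*$ are defined and bounded for $y\in D_{4\varrho}$ and small $\nu$. Fix an integer $j\geq2$. Constants may depend on $\varrho$ and $j$, but not on the small parameters $\lambda,\kappa,\kappa_1,\kappa_2,d$.

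\subsection{A normal form}
Put $\tau=\nu-d$ and
\[
P=P_*+\kappa P_1,\qquad Z=Z_*+\kappa Z_1,\qquad k=k_*+\kappa k_1 .
\]
Subtract from \eqref{eq:Z}--\eqref{eq:k} the equations for $(Z_*,k_*)$ and divide by $\kappa$. Since $\Lambda$ contains a factor $\kappa$, the result is holomorphic in all the parameters. It has the form
\begin{equation}\label{eq:diff}
\partial_\tau Z_1=bP_1+A_1(Z_1,k_1)+Q_1,\qquad \partial_\tau k_1=\calB P_1+A_2(Z_1,k_1)+Q_2,\qquad b=\frac{2k_*}{m_*}.
\end{equation}
Here $\calB,A_1,A_2$ are linear differential operators in $y$. The order of $\calB$ is one, and $A_i$ has order $i$ in $Z_1$ and $i-1$ in $k_1$. The letter $Q$ denotes a holomorphic function of $(Z_1,k_1,P_1,\omega,\sigma)$ and finitely many of their $y$-derivatives which vanishes to second order at the origin. The unknown
\[
\xi=k_1-\calB(Z_1/b)
\]
satisfies an equation with no term linear in the control:
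\begin{equation}\label{eq:xi}
\partial_\tau\xi=\calL Z_1+A_3\xi+Q_3 .
\end{equation}
Here $\calL$ has order at most two and $A_3$ has order at most one. Let $e_*=-(fP_*)_\nu=12+O(\lambda)$ and $a=2\sqrt{2fe_*}/m_*$. We write $a_0,b_0,m_0,\calL_0$ for the values of $a,b,m_*,\calL$ at $\tau=0$.

\begin{lemma}\label{lem:L}
For small parameters and $\varrho\le\varrho'\le2\varrho$, the operator $\calL_0$ has a right inverse $\calR$ with $\|\calR F\|_{\varrho'}\le C\|F\|_{\varrho'}$.
\end{lemma}
\begin{proof}
First let all the parameters vanish, so that $m_*=2r$, $k_*=1/r$ and $r^2=1+\tau$. Set $m_1=((yZ_1)_y-P_1)/4r$ and $\mathcal D=2(1-y/r^2)\partial_y+r^{-2}$. Then \eqref{eq:diff} is
\begin{equation}\label{eq:limit}
\partial_\tau Z_1=-8rk_1-\frac{4m_1}r,\qquad \partial_\tau k_1=\frac{\mathcal Dm_1}{4r^2}-\frac{k_1+y\partial_yk_1}{r^2}.
\end{equation}
Hence $\xi=k_1+\mathcal DZ_1/16r$, and
\[
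\partial_\tau\xi=\Big(\partial_\tau\frac{\mathcal D}{16r}\Big)Z_1-\Big(\partial_y+\frac3{2r^2}\Big)k_1 .
\]
Substituting $k_1=\xi-\mathcal DZ_1/16r$ and setting $r=1$ gives
\[
16\,\calL_0=2(1-y)\partial_y^2+\partial_y .
\]
The only singular point is $y=1$. It is regular singular, with exponents $0$ and $\frac32$. For small parameters $\calL_0$ is a second order operator with nearby coefficients. So it has exactly one singular point $y_e$ in $D_{3\varrho}$, which is real and regular singular, with exponents $0$ and approximately $\frac32$. As no exponent is a positive integer, the Frobenius recursion gives a unique holomorphic solution of $\calL_0X=F$ near $y_e$ with $X(y_e)=0$, with uniform bounds on a fixed disc. It extends to the convex set $D_{\varrho'}$ along rays from $y_e$, and Gr\"onwall's inequality gives the estimate.
\end{proof}

When $\partial_yP_1$ is close to $\tau^{2j}$ and $\omega_y=O(\tau^{j+1})$, we take the solution $w$ of \eqref{eq:ew} that is close to $\sqrt{2f\partial_yP_1/e_*}$. The leading part of the system for small $\tau$ is then the \emph{model system}
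\begin{equation}\label{eq:model}
\partial_\tau Z_1=b_0P_1,\qquad\partial_\tau\xi=\calL_0Z_1,\qquad \partial_\tau\sigma=-a_0\sqrt{\partial_yP_1},\qquad\partial_\tau\omega=\sigma/m_0 .
\end{equation}
Let $(Z^\circ,\xi^\circ,\sigma^\circ,\omega^\circ)$ be its solution with $P_1=y\tau^{2j}$ that vanishes at $\tau=0$. The four components are homogeneous in $\tau$, of degrees $2j+1$, $2j+2$, $j+1$ and $j+2$. We measure the distance from this solution by
\[
\calE(\tau)=\Big(\frac{Z_1-Z^\circ}{\tau^{2j+1}},\ \frac{\xi-\xi^\circ}{\tau^{2j+2}},\ \frac{\sigma-\sigma^\circ}{\tau^{j+1}},\ \frac{\omega-\omega^\circ}{\tau^{j+2}}\Big).
\]

\subsection{Exact controllability}
\begin{proposition}\label{prop:control}
There are $\epsilon_0,d_0>0$ with the following property. Let $d>0$, let all five parameters be at most $d_0$ in size, and let data $(Z_1,k_1,\sigma,\omega)$ be given at $\tau=d$ with $\|\calE(d)\|_{2\varrho}\le\epsilon_0$. Then there are a control $P_1$ and a solution of \eqref{eq:m}--\eqref{eq:ew} on $(0,d]\times D_\varrho$ with these data. They are smooth in $\tau$, and $P_1=y\tau^{2j}$ for $\tau\geq\frac9{10}d$. For every $\alpha\geq0$,
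\begin{equation}\label{eq:flat}
\|\partial_\tau^\alpha(P_1,Z_1,k_1)\|_\varrho\le C_\alpha\tau^{2j-\alpha},\qquad
\|\partial_\tau^\alpha(w,\sigma,\omega)\|_\varrho\le C_\alpha\tau^{j-\alpha}.
\end{equation}
\end{proposition}

We use the abstract Cauchy--Kovalevskaya theorem \cite{Nis} in the following form. Suppose that $\mathcal F(t,Y)$ is continuous in $t$, that $\|\mathcal F(t,0)\|_{\varrho_0}\le C$, and that
\[
\|\mathcal F(t,Y)-\mathcal F(t,\tilde Y)\|_{\varrho'}\le\frac{C}{\varrho''-\varrho'}\|Y-\tilde Y\|_{\varrho''}
\]
whenever $\varrho'<\varrho''\le\varrho_0$ and $\|Y\|_{\varrho''},\|\tilde Y\|_{\varrho''}<1$. Then the problem $\partial_tY=\mathcal F(t,Y)$, $Y(0)=0$, has a unique solution with $\|Y(t)\|_{\varrho'}<1$ for $|t|<c_0(\varrho_0-\varrho')$. Here $c_0>0$ depends only on $C$ and on an upper bound for $\varrho_0$.

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Let $0<\delta<\varrho/20$ be small, and set
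\[
\tau_i=2^{-i}d,\qquad \delta_i=\frac{\delta}{(i+1)^2},\qquad \varrho_0=2\varrho,\qquad\varrho_{i+1}=\varrho_i-6\delta_i,\qquad \epsilon_0=\delta^5 .
\]
Then $\varrho_i>\frac32\varrho$ for all $i$. Suppose the solution has been constructed down to $\tau_i$, with
\begin{equation}\label{eq:IH}
\|\calE(\tau_i)\|_{\varrho_i}\le\delta_i^5 .
\end{equation}
Write $\calE(\tau_i)=(\calE_1,\dots,\calE_4)$, and $\tau=\tau_it$ with $t\in[\frac12,1]$. Integrals in $t$ are over this interval.

{\bf Step 1: The control.} We take $P_1=\tau_i^{2j}(yt^{2j}+\eta(t,y))$ and put $\tilde\eta=\sqrt{t^{2j}+\eta_y}-t^j$. Integrating \eqref{eq:model} shows that the model system leads from the given data to $\calE(\tau_{i+1})=0$, provided that
\begin{equation}\label{eq:moments}
\int\eta\,dt=\frac{\calE_1}{b_0},\quad \int(1-t)\eta\,dt=\frac{\calR\calE_2}{b_0},\quad
\int\tilde\eta\,dt=-\frac{\calE_3}{a_0},\quad\int(1-t)\tilde\eta\,dt=-\frac{m_0\calE_4}{a_0}.
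\end{equation}
Because $j\geq2$, the four functions $1$, $1-t$, $\frac12t^{-j}$, $\frac12(1-t)t^{-j}$ are linearly independent on every interval. Fix real functions $\beta_1,\dots,\beta_4\in C_c^\infty(\frac12,\frac9{10})$ dual to them, and let
\[
\eta=\beta_1\frac{\calE_1}{b_0}+\beta_2\frac{\calR\calE_2}{b_0}+\beta_3\int_0^y\alpha_3+\beta_4\int_0^y\alpha_4 .
\]
The first two conditions in \eqref{eq:moments} hold for any $\alpha_3,\alpha_4$. For each $y$, the last two are holomorphic equations for the two numbers $\alpha_3(y),\alpha_4(y)$, and their linear part is the identity. On $D_{\varrho_i-\delta_i}$ the other quantities in these equations are $O(\delta_i^4)$, by \eqref{eq:IH}, Lemma~\ref{lem:L} and Cauchy's estimate. For small $\delta$ the implicit function theorem gives holomorphic solutions $\alpha_3,\alpha_4=O(\delta_i^4)$. On $D_{\varrho_i-2\delta_i}$ the functions $\eta$ and $\calE(\tau_i)$ are then $O(\delta_i)$, together with four $y$-derivatives. We now fix $\delta$.

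{\bf Step 2: Existence on the layer.} Let
\[
X=\big(\tau_i^{-2j-1}(Z_1,\partial_yZ_1,k_1),\ \tau_i^{-j-1}(\sigma,\omega,\partial_y\omega)\big),\qquad \hat P=yt^{2j}+\eta .
\]
By \eqref{eq:m}, \eqref{eq:Z} and \eqref{eq:om}, the quantities $m$, $Z_\nu$ and $\omega_\nu$ are functions of $X$ and the control, and contain no derivative of $X$. By \eqref{eq:ew} the same is true of $e$ and $w$. For bounded $X$ and small $\tau_i$ we have
\[
e=e_*+O(\tau_i),\qquad \tau_i^{-j}w=\sqrt{2f\hat P_y/e_*}+O(\tau_i),
\]
since $\hat P_y$ is close to $t^{2j}\geq4^{-j}$. Equations \eqref{eq:k} and \eqref{eq:sig}, and the $y$-derivatives of \eqref{eq:Z} and \eqref{eq:om}, are affine in $\partial_yX$. So the system takes the form
\begin{equation}\label{eq:layer}
\partial_tX=F+\tau_i\big(F_1(t,y,X)\,\partial_yX+F_0(t,y,X)\big),\qquad
F=\Big(b\hat P,\ \partial_y(b\hat P),\ \calB\hat P,\ -a\sqrt{\hat P_y},\ 0,\ 0\Big).
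\end{equation}
Here $F_0,F_1$ are smooth in $t$, holomorphic in $(y,X)$, and uniformly bounded for $X$ in any fixed ball once $d_0$ is small. On $D_{\varrho_i-2\delta_i}$ the functions $F$ and $X|_{t=1}$ are uniformly bounded, together with their first $y$-derivatives. We apply the abstract theorem to $Y=X-X|_{t=1}-\int_1^tF$, in the time variable $\tau_i(t-1)$. If $d_0$ is small, then $\tau_i\le c_0\delta_i$ for all $i$. We obtain a solution for $t\in[\frac12,1]$ with $\|X\|_{\varrho_i-3\delta_i}\le C$. Its second and last components remain the $y$-derivatives of its first and fifth, because the differences are constant in $t$.

{\bf Step 3: The new error.} In this step $O_*(\cdot)$ denotes a bound up to a factor $C\delta_i^{-C}$. Each of the finitely many uses of Cauchy's estimate costs a fixed fraction of the remaining margin $3\delta_i$. By Step 2, the functions $Z_1,k_1,\xi$ are $O_*(\tau_i^{2j+1})$, and $\sigma,\omega$ are $O_*(\tau_i^{j+1})$. Hence $Q_3=O_*(\tau_i^{2j+2})$. Integrating \eqref{eq:xi} and \eqref{eq:om} from $\tau_i$ and using \eqref{eq:IH}, we improve two of these bounds:
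\[
\xi=O_*(\tau_i^{2j+2}),\qquad\omega=O_*(\tau_i^{j+2}).
\]
Insert this into \eqref{eq:xi} and \eqref{eq:om}, use \eqref{eq:layer} for $Z_1$ and $\sigma$, and freeze the coefficients at $\tau=0$. We find that the four equations \eqref{eq:model} hold up to errors
\[
O_*(\tau_i^{2j+1}),\qquad O_*(\tau_i^{2j+2}),\qquad O_*(\tau_i^{j+1}),\qquad O_*(\tau_i^{j+2}).
\]
Integrating over the layer, whose length is $\tau_i/2$, and using Step 1, we conclude that
\[
\|\calE(\tau_{i+1})\|_{\varrho_{i+1}}\le C\delta_i^{-C}\tau_i .
\]
The $\tau_i$ decay exponentially and the $\delta_i$ polynomially. So for small $d_0$ the right side is at most $\delta_{i+1}^5$ for every $i$. This closes the induction.

The control equals $y\tau^{2j}$ near each $\tau_i$, so it is smooth on $(0,d]$. By the equations, so is the solution. Differentiating \eqref{eq:layer} in $t$ and using Cauchy's estimate between $D_{3\varrho/2}$ and $D_\varrho$, we bound all $t$-derivatives of $X$ uniformly in $i$. This gives \eqref{eq:flat}.
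\end{proof}

\section{Matching to the exterior}\label{sec:match}
We first record what \eqref{eq:m}--\eqref{eq:k} mean at $\lambda=0$. Let $\Phi(\varpi,z)$ be a function on Euclidean space, and put $\nu=\Phi$, $y=\varpi^2$, $m=|\nabla\Phi|$ and $k=\Phi_\varpi/\varpi m$. Then \eqref{eq:k} is an identity. Equations \eqref{eq:m}--\eqref{eq:Z} say that $d(yZ)$ equals the one-form
\begin{equation}\label{eq:alpha}
\alpha=(|\nabla\Phi|^2+P)\,dy-4\varpi\Phi_\varpi\,d\Phi,\qquad\text{which satisfies}\qquad d\alpha=(2\Delta_3\Phi+P_\nu)\,d\Phi\wedge dy .
\end{equation}
For $\lambda\neq0$ the equations \eqref{eq:m}--\eqref{eq:k} differ from these Newtonian ones by $O(\lambda^2+\lambda\kappa)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reversing $\varphi$ if necessary, we assume $J>0$. Let $j=K+2$. We take $\varrho$ small enough for the analytic continuation of $g_{\rm ext}$ used below. All error terms are uniform on the complex domains concerned.

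{\bf Step 1: The limiting solution.} Let $\lambda=\kappa=\kappa_1=\kappa_2=0$ and $P_1=y\tau^{2j}$. Let $X^0=(Z_1^0,k_1^0,\sigma^0,\omega^0)$ be the analytic solution that vanishes at $\tau=0$. The pair $(Z_1^0,k_1^0)$ solves \eqref{eq:limit} with $r^2=1+d+\tau$. That system preserves affine functions of $y$, so it reduces to linear ordinary differential equations. The other two components are independent of $y$, with
\[
\sigma^0=\partial_r\omega^0,\qquad r^{-4}\partial_r(r^4\sigma^0)=-2\sqrt{24}\,\tau^j .
\]
Integrating these equations and \eqref{eq:xi} from $\tau=0$ gives $\|\calE(\tau)\|_{3\varrho}\le C\tau$ for $X^0$, with $C$ independent of $d$. We fix $d\le d_0$ so small that
\begin{equation}\label{eq:start}
\|\calE(d)\|_{3\varrho}\le\tfrac12\epsilon_0\qquad\text{for }X^0 ,
\end{equation}
that $2d<\varrho$, and that $R:=\sqrt{1+2d}<r_1$. Put $R_0=\sqrt{1+d}$ and $T(r)=(r^2-R_0^2)^{2j}$.

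{\bf Step 2: The parameters.} Since $\sigma^0(R)<0$, we can define $\vartheta>0$ by
\begin{equation}\label{eq:theta}
\sigma^0(R)=-\frac{6J\mu_0^2}{\vartheta M^2R^4},\qquad \mu_0=2R^3 .
\end{equation}
Let $\kappa=\vartheta^2\lambda$. By Proposition~\ref{prop:core}(3), there are constant multiples $\kappa_1,\kappa_2$ of $\kappa$ for which
\begin{equation}\label{eq:cpm}
c_+=0,\qquad c_-=-\frac\kappa6\int_{R_0}^Rr^4T\,dr .
\end{equation}
This $c_-$ is negative, so $\kappa_1>0$ and the flow in the core is real. The only free parameter is now $\lambda$, which will tend to zero. The boundary of the body will be
\[
\Gamma=\{P=0\},\qquad P=P_*(\nu)+\kappa y\tau^{2j}.
\]
It is an analytic graph $\tau=\tau_\Gamma(y)=d+O(\kappa)$.

{\bf Step 3: To first order the exterior field is a monopole.} We use the coordinates of Proposition~\ref{prop:core}(3). Let $\Psi$ be the analytic solution of
\[
\Delta_3\Psi=-\frac{\varpi^2T'(r)}{4r}=\frac{rT'(r)}6(Y_2-1)
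\]
with zero Cauchy data at $r=R_0$. Let
\[
\Phi=r^2-1+\dot\nu_0+c_-r^{-3}Y_2+\kappa\Psi .
\]
The static layer satisfies $2\Delta_3\nu+P_*'(\nu)=O(\lambda^2)$, and $P_*''=O(\lambda)$. Hence $2\Delta_3\Phi+P_\nu(\Phi,\varpi^2)=O(\kappa^2)$. Define $m^\Phi,k^\Phi$ as above, and define $yZ^\Phi$ by integrating $\alpha$ from the axis along the level curves of $\Phi$. By \eqref{eq:alpha}, these functions solve \eqref{eq:m}--\eqref{eq:k} up to $O(\kappa^2)$. They agree with $Z_*,k_*$ up to $O(\kappa)$ everywhere, and up to $O(\kappa^2)$ at $\tau=0$. By uniqueness of the an\-a\-lyt\-ic solution of \eqref{eq:limit},
\begin{equation}\label{eq:first}
(Z^\Phi,k^\Phi)=(Z_*,k_*)+\kappa(Z_1^0,k_1^0)+O(\kappa^2).
\end{equation}

For any function $\phi(r)$ we have $\Delta_3(\phi Y_2)=r\big(r^{-4}(r^3\phi)'\big)'Y_2$. So by \eqref{eq:cpm} the nonradial part of $\Phi$ is $\kappa\phi Y_2$, where
\[
\phi(r)=-\frac1{6r^3}\int_r^R\tilde r^4T(\tilde r)\,d\tilde r,\qquad\phi(R)=0,\qquad\phi'(R)=\frac{RT(R)}6 .
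\]
Write $\Gamma=\{r=R+\kappa(R_1+R_2Y_2)+O(\kappa^2)\}$. The $Y_2$ component of the equation $P=0$ is $-24RR_2-\frac23R^2T(R)=0$. Thus $6R_2+\phi'(R)=0$. The monopole which has the same Cauchy data as $r^2-1$ at $r=R$ has the form $\text{const}-\mu_0/r$, and $r^2-1$ exceeds it by $3(r-R)^2+O((r-R)^3)$. Consequently the $Y_2$ components of the Cauchy data of $\Phi$ and of this monopole agree on $\Gamma$ up to $O(\kappa^2)$. The two radial components are matched by adjusting the two constants in the monopole. We obtain $\mu=\mu_0+O(\kappa)$ and a bounded constant $\nu_\infty$ such that
\begin{equation}\label{eq:mono}
\Phi-(\nu_\infty-\mu/r)\quad\text{and its gradient are }O(\kappa^2)\text{ on }\Gamma .
\end{equation}

{\bf Step 4: The exact exterior data.} Let $\ell=\lambda\mu/M$, and let $x=(W,z)$. Consider the metric \eqref{eq:circ} with potentials
\[
U(x/\ell)+\lambda\nu_\infty,\qquad q=e^{2\gamma(x/\ell)}dx^2,\qquad \ell^{-1}e^{2\lambda\nu_\infty}\bar\omega(x/\ell)+\text{const},
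\]
where $U,\gamma,\bar\omega$ are those of $g_{\rm ext}$. It is isometric to $\ell^2e^{-2\lambda\nu_\infty}g_{\rm ext}$, the constant being absorbed by a rotation of $\varphi$ linear in $t$. By \eqref{eq:adm} and \eqref{eq:scale}, for $r$ near $1$ this metric has
\[
\nu=\nu_\infty-\frac\mu r+O(\lambda^2),\qquad q=dx^2+O(\lambda^2),\qquad \omega=\omega_\infty+\frac{2J\mu_0^2}{\vartheta M^2r^3}+O(\lambda).
\]
We choose the free constant $\omega_\infty$ so that $\omega=\omega^0(R)+O(\lambda)$ at $r=R$. The metric defines an exact solution $(Z^e,k^e,\sigma^e,\omega^e)$ of \eqref{eq:m}--\eqref{eq:sig} with $P=e=0$.

By \eqref{eq:mono}, the functions $m^e,k^e$ agree with $m^\Phi,k^\Phi$ on $\Gamma$ up to $O(\kappa^2)$. Integrating $\alpha$ along $\Gamma$ from the axis, we get the same for $Z^e$ and $Z^\Phi$. Then \eqref{eq:m} gives it for their $y$-derivatives. Together with \eqref{eq:first} and \eqref{eq:theta}, this shows that
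\begin{equation}\label{eq:data}
\Big(\frac{Z^e-Z_*}\kappa,\ \frac{k^e-k_*}\kappa,\ \sigma^e,\ \omega^e\Big)=X^0+O(\lambda)\qquad\text{on }\Gamma,\ y\in D_{3\varrho},
\end{equation}
and likewise for the $y$-derivatives of the first and last components.

Now solve the fluid system, with $P_1=y\tau^{2j}$, from the data \eqref{eq:data} on $\Gamma$. As in Section~\ref{sec:control}, it is an analytic first order system for $(Z_1,\partial_yZ_1,k_1,\sigma,\omega,\partial_y\omega)$. The curve $\Gamma$ is noncharacteristic because $\tau_\Gamma'=O(\kappa)$. The data for the two derivative components are compatible with the others, since \eqref{eq:m}, \eqref{eq:Z} and \eqref{eq:om} are the same on both sides where $P=0$. By the Cauchy--Kovalevskaya theorem the solution exists for $y\in D_{5\varrho/2}$ and for $\tau$ in a neighborhood of $d$ that is independent of $\lambda$. It converges there to $X^0$ as $\lambda\to0$. In view of \eqref{eq:start}, it satisfies $\|\calE(d)\|_{2\varrho}\le\epsilon_0$ for all small $\lambda$.

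{\bf Step 5: Assembling the spacetime.} Proposition~\ref{prop:control} continues this solution, with a modified control, to $0<\tau\le d$. Near $\tau=d$ the two solutions coincide, by uniqueness. By \eqref{eq:flat}, the continuation joins the static layer along $\tau=0$, with $Z,k,\omega,\sigma,P,e,w$ of class $C^{j-1}=C^{K+1}$. Throughout $0\le\tau\le\tau_\Gamma$ we have
\[
e=12+O(\lambda),\qquad P_\nu=-12+O(\lambda),\qquad c=1-\frac y{1+\nu}+O(\lambda),\qquad v=O(\lambda).
\]
So Lemma~\ref{lem:converse} applies. It gives a $C^K$ shell of fluid which extends the part $\{\nu\le d\}$ of the solution in Proposition~\ref{prop:core}. In the shell $P$ is positive up to $\Gamma$, where it has a simple zero, and $\rho,\frakn^2,s$ all equal $12\lambda(1+O(\lambda))$. The velocity is tangent to $\Gamma$. In $\{\nu\le d\}$ the required bounds, including $p>0$, follow from Proposition~\ref{prop:core}(1).

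Outside $\Gamma$ we attach the vacuum metric of Step 4. The functions $Z,k,m,\omega,\sigma,\omega_y$ and $P$ are continuous across $\Gamma$. By \eqref{eq:frame} and \eqref{eq:hess0}, so are $q$, $d\nu$, $dW$, $d\omega$ and $\nabla^2W$. This gives the continuity of the first fundamental form, and of the components of the second fundamental form along the Killing orbits. The mixed components vanish by the symmetry $(t,\varphi)\mapsto(-t,-\varphi)$. The remaining component is determined by $d\nu$ and the geodesic curvature $h_\Gamma$ of $\Gamma$ in $q$. If $n_\Gamma,l_\Gamma$ are the unit normal and tangent, then
\[
h_\Gamma\,l_\Gamma W=l_\Gamma(n_\Gamma W)-\nabla^2W(n_\Gamma,l_\Gamma),
\]
and $l_\Gamma W\neq0$ off the equator. So $h_\Gamma$ is continuous too, and the junction conditions hold.

Finally multiply the metric by $\ell^{-2}e^{2\lambda\nu_\infty}$, and divide $\rho,p,\frakn^2,s$ by the same constant. This preserves \eqref{eq:EE}--\eqref{eq:eos} and turns the exterior into $g_{\rm ext}$ itself. The radius of the body becomes comparable to $M/\lambda$.
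\end{proof}

\section{Rigid rotation}\label{sec:rigid}
We use Hartle's units, $G_{\mu\nu}=8\pi T_{\mu\nu}$, and the notation of this section is independent of the previous ones. The static metric is $-N^2dt^2+\varepsilon^{-2}dr^2+r^2g_{S^2}$, with $\varepsilon^2=1-2m(r)/r$. A prime denotes $\varepsilon r\,d/dr$. Let $\bar\omega>0$ be the angular velocity of the fluid relative to the local inertial frames, and put
\[
\mu=\frac{N'}N,\quad L=\varepsilon+\mu,\quad b=rN,\quad\frakp=16\pi r^2p,\quad\frakq=16\pi r^2(\rho+p),\quad y=\frac{r\bar\omega}N,\quad x=\frac{r\bar\omega'}N .
\]
The static equations and the first order equation for $\bar\omega$ give $x\geq0$ and
\begin{equation}\label{eq:bg}
\begin{gathered}
b'=Lb,\qquad\frakp=2(L^2-\mu^2-1),\qquad L'=\tfrac12\frakp-\mu^2,\\
\mu'=-L\mu+\tfrac14\frakq+\tfrac12\frakp,\qquad x'=-2\varepsilon x+\frakq y .
\end{gathered}
\end{equation}
The equations of \cite{Ha} for the quadrupole functions $h_2,v_2$ take the form
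\begin{equation}\label{eq:hartle}
v_2'=-2\mu h_2+\frac L6(x^2+\frakq y^2),\qquad
\Big(\frac{bh_2}\mu\Big)'=-\frac{2bv_2}{\mu^2}+\frac b6(x^2+\frakq y^2)+\frac{b(\frakq y^2-x^2)}{12\mu^2}.
\end{equation}
Both functions are continuous, with $h_2=O(r^2)$ and $v_2=O(r^4)$ at the center. Outside the star $v_2$ decays, and
\[
x=\frac{6J}{r^2},\qquad h_2=J^2\Big(\frac1{Mr^3}+\frac1{r^4}\Big)+A\,Q_2^2\Big(\frac rM-1\Big),\qquad Q=\frac{J^2}M+\frac85AM^3,
\]
where $Q_2^2>0$ is the associated Legendre function. We have to show that $A>0$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The idea is to subtract from $v_2,h_2$ expressions that equal their Kerr values in vacuum and make sense inside the star. Let
\[
X=v_2+\frac{x^2}{36},\qquad Y=\frac b\mu\Big(h_2-\frac{x^2(L+2\mu)}{36\mu}\Big).
\]
From \eqref{eq:bg} and \eqref{eq:hartle} we get $X'=-2\mu^2b^{-1}Y+S_1$ and $Y'=-2b\mu^{-2}X+S_2$, where
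\[
S_1=\frac{\frakq}{36}(6Ly^2+2xy),\qquad
S_2=\frac b{36\mu^2}\Big(\frakq\big((6\mu^2+3)y^2-2(L+2\mu)xy\big)+(\frakq+2\frakp)\frac{L+\mu}{2\mu}x^2\Big).
\]
Outside the star $Y=Ab\mu^{-1}Q_2^2$, $S_1=0$, and $X\to0$ at infinity. So $X$ and $Y$ both have the sign of $A$ there.

Let $(X_0,Y_0)$ be the homogeneous solution that is regular at the center, normalized so that $X_0<0<Y_0$ for small $r$. The equations preserve these signs. The ratio $\mathfrak r=\mu^2Y_0/(b|X_0|)$ tends to $2$ at the center and satisfies
\[
\mathfrak r'=2-2\mathfrak r^2+(2\mu'/\mu-L)\,\mathfrak r .
\]
The Wronskian $XY_0-YX_0$ vanishes at the center. Inside the star its derivative is
\begin{equation}\label{eq:wr}
\frac{b|X_0|\frakq}{36\mu^2}\Big((6\mu^2+3+6L\mathfrak r)y^2-2(L+2\mu-\mathfrak r)xy+\Big(1+\frac{2\frakp}\frakq\Big)\frac{L+\mu}{2\mu}x^2\Big).
\end{equation}
It suffices to prove that this is positive.

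Since the density is nonincreasing, so are $m/r^3$ and $\varepsilon r^{-1}dN/dr$ (Buchdahl \cite{Bu}). Integrating the latter from the center gives $N\geq N\mu/(1+\varepsilon)$. With $\frakp\geq0$ we obtain
\[
\frac{1-\varepsilon^2}{2\varepsilon}\le\mu\le1+\varepsilon,\qquad\frac13\le\varepsilon\le1,\qquad 0\le\frakq-\frakp\le6(1-\varepsilon^2).
\]
Therefore $2\mu'/\mu-L\geq-3\big(\mu-\varepsilon+(1-\varepsilon^2)/\mu\big)\geq-5$. For the last inequality, note that the expression in parentheses is convex in $\mu$, with the values $(1+\varepsilon^2)/2\varepsilon$ and $2-\varepsilon$ at the endpoints. Thus $\mathfrak r'\geq\frac19$ whenever $\mathfrak r=\frac13$, and so $\mathfrak r\geq\frac13$ everywhere. As $x,y\geq0$, we may replace $\mathfrak r$ by $\frac13$ in \eqref{eq:wr}. The resulting quadratic form is positive definite if $(1+2\frakp/\frakq)F_1>F_2$, where
\begin{align*}
F_1&=(6\mu^2+3+2L)\frac{L+\mu}{2\mu}\geq6\mu^2+3\varepsilon\mu+2\mu+3\varepsilon+3,\\
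F_2&=\big(L+2\mu-\tfrac13\big)^2\le9\mu^2+6\varepsilon\mu-2\mu+\tfrac49 .
\end{align*}
If $\mu\le\frac32$, then $F_1-F_2\geq-3\mu^2+(4-3\varepsilon)\mu+3\varepsilon+\frac{23}9$. This is concave in $\mu$ and positive at $\mu=0$ and $\mu=\frac32$. If $\mu\geq\frac32$, then $\varepsilon\geq\frac12$, $\frakp\geq\frac32$ and $\frakq-\frakp\le\frac92$. Hence $1+2\frakp/\frakq\geq\frac32$, and $\frac32F_1>F_2$ by the displayed bounds. So the Wronskian is positive at the surface of the star, and $A>0$.
\end{proof}

\end{document}
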